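\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ma}{\mathbf}
\newcommand{\x}{\ma{x}}
\newcommand{\y}{\ma{y}}
\newcommand{\z}{\ma{z}}
\newcommand{\cc}{\ma{c}}
\newcommand{\A}{\ma{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\sS}{\mathfrak{S}}
\newcommand{\sJ}{\mathfrak{J}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
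\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\begin{document}

\title{On the least zero of a quadratic form of given signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a non-singular integral quadratic form of signature $(r,s)$, where
$r\geq s\geq 1$ and $r+s\geq 5$. In 1985 Schlickewei bounded the least
non-trivial zero of $Q$ by a power of its height, and conjectured that his
exponent is optimal. Schmidt confirmed this when $r\geq s+3$ or $(r,s)=(3,2)$.
We show that the conjecture fails for every other signature, and that the
correct exponent is $r/(2s)$ for all but finitely many signatures.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q\in\Z[X_1,\ldots,X_n]$ be a non-singular indefinite quadratic form in
$n\geq 5$ variables, with signature $(r,s)$. After multiplying by $\pm2$ we may
suppose that $r\geq s\geq 1$, and that $Q$ is given by a symmetric integer
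matrix $(A_{ij})$. Its height is $\|Q\|:=\max|A_{ij}|$. Meyer's theorem
guarantees a non-trivial zero, and so we may define
$$
z(Q):=\min\Big\{\max_i|x_i|:~\x\in\Z^n,~\x\neq\ma{0},~Q(\x)=0\Big\}.
$$
Our subject is the infimum $\rho(r,s)$ of the exponents $\rho$ for which
$z(Q)\ll\|Q\|^{\rho}$ holds uniformly over all forms of signature $(r,s)$.

Cassels \cite{cassels} showed that $\rho(r,s)\leq (n-1)/2$, and Watson
\cite{watson} replaced this by $\max\{2,r/2\}$. The best general result is that
of Schlickewei \cite{schl}, who proved that $z(Q)\ll\|Q\|^{\beta(r,s)}$, with
\begin{equation}\label{beta}
\beta(r,s):=\begin{cases}
r/(2s), & \text{if $r\geq s+3$,}\\
(s+2)/(2s-2), & \text{if $r=s+1$ or $r=s+2$,}\\
(s+1)/(2s-4), & \text{if $r=s$.}
\end{cases}
\end{equation}
He conjectured that this exponent is best possible. Schmidt \cite{schmidt}
constructed forms which show that
\begin{equation}\label{lower}
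\rho(r,s)\geq \frac{r}{2s},
\end{equation}
and also that $\rho(3,2)=2$. This settles the conjecture when $r\geq s+3$ or
$(r,s)=(3,2)$. The three families $r=s$, $s+1$, $s+2$ have otherwise remained
open. An account of the problem is given by Buterus, G\"otze and Hille
\cite[\S 1.2]{bgh}. The exponent \eqref{beta} also governs the effective forms
of the Oppenheim conjecture obtained in \cite{bgh} and in
\cite[Theorem 1.3]{bghm}.

The gap has a simple source. Schlickewei finds a rational subspace of small
height on which $Q$ vanishes, and takes a short vector in it. A subspace of
dimension $s$ would give the exponent $r/(2s)$. When $r\leq s+2$, however, there
may be a $p$-adic obstruction to the existence of such a subspace. We shall
count zeros by the circle method instead.

\subsection{Forms in many variables}

Our first result determines the exponent for all but finitely many signatures.

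\begin{theorem}\label{t:sharp}
Let $Q$ be a non-singular integral quadratic form of signature $(r,s)$, with
$r\geq s\geq 1$ and $2r-s\geq 25$. Then we have
$$
z(Q)\ll\|Q\|^{r/(2s)}.
$$
In particular $\rho(r,s)=r/(2s)$.
\end{theorem}

There is no hypothesis on the discriminant or the eigenvalues of $Q$, and there
is no $\ve$ in the exponent. Schmidt's examples show that only the implied
constant can be improved. When $r=s$ this is already clear from the form
$$
a(X_1^2+\cdots+X_s^2)-(a+1)(X_{s+1}^2+\cdots+X_{2s}^2).
$$
The first signature covered in each of the three open families is shown below.

\begin{center}
\begin{tabular}{|l||l|l|}
\hline
$(r,s)$ & $\beta(r,s)$ & $\rho(r,s)$\\
\hline\hline
$(23,21)$ & $23/40$ & $23/42$\\
$(24,23)$ & $25/44$ & $12/23$\\
$(25,25)$ & $13/23$ & $1/2$\\
\hline
\end{tabular}
\end{center}

The proof requires us to work with arbitrary lattices and regions. By a
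\emph{body} we shall mean a compact convex set with non-empty interior, which is
symmetric about the origin.

\begin{theorem}\label{t:body}
Let $m,n$ be positive integers with $n\leq\min\{2m,3m-25\}$. Let $\La$ be a
lattice of rank $n$, and let $b$ be a symmetric bilinear form on $\La\otimes\R$
which is integral on $\La$. Assume that $b$ has at most $m$ positive and at most
$m$ negative eigenvalues. Let $T\geq 1$, and let $\CC$ be a body with
$|b|\leq T$ on $\CC\times\CC$. If $b(\x,\x)\neq0$ for every non-zero
$\x\in\La\cap\CC$, then
$$
\#(\La\cap\CC)\ll T^{m/2}.
$$
\end{theorem}

Here $b$ is allowed to be singular. To deduce Theorem \ref{t:sharp}, suppose
that $X\geq 1$ and that $\CC=[-X,X]^n$ contains no non-trivial zero of $Q$.
Taking $m=r$ and $T=n^2\|Q\|X^2$ gives $X^n\ll(\|Q\|X^2)^{r/2}$, whence
$X\ll\|Q\|^{r/(2s)}$. If we take $\CC$ to be the ellipsoid
$\sum|A_i|x_i^2\leq T$ instead, we obtain a weighted estimate for diagonal forms.

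\begin{cor}
Let $(r,s)$ be as in Theorem \ref{t:sharp}, and let $A_1,\ldots,A_n$ be non-zero
integers, of which $r$ are positive and $s$ are negative. Then the equation
$\sum A_ix_i^2=0$ has an integer solution with
$$
0<|A_1|x_1^2+\cdots+|A_n|x_n^2\ll|A_1\cdots A_n|^{1/s}.
$$
\end{cor}

For $r\leq s+2$ this improves the exponent $(2\beta(r,s)+1)/n$ in
\cite[Theorem 1.1]{bgh}.

\subsection{The remaining signatures}

There are $61$ signatures, all with $6\leq n\leq 48$, which are covered neither
by Theorem \ref{t:sharp} nor by Schmidt's work. We have not determined
$\rho(r,s)$ for these. A second argument shows, however, that it never takes the
conjectured value.

\begin{theorem}\label{t:all}
Let $r+s\geq 6$ and $s\leq r\leq s+2$. Then we have $\rho(r,s)<\beta(r,s)$.
\end{theorem}

The saving is effectively computable, but small. Together with Schmidt's results
it decides Schlickewei's conjecture for every signature.

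\begin{cor}
Let $r\geq s\geq 1$ and $r+s\geq 5$. Then $\rho(r,s)=\beta(r,s)$ if and only if
$r\geq s+3$ or $(r,s)=(3,2)$.
\end{cor}

The closest earlier use of the circle method is that of Browning and Dietmann
\cite{bd}, who improved Cassels' bound for forms of large discriminant. Their
estimate does not improve on \eqref{beta} when $r\leq s+2$, but we shall borrow
two of their techniques. One is to apply Heath-Brown's form of the circle method
\cite{hb} uniformly in $Q$, with a weight defined along the eigenvectors. The
other is to control the local densities by passing to sublattices on which $Q$
has a common factor.

\subsection{Outline of the paper}

The tools common to both arguments are assembled in \S\ref{s:prelim}. In
\S\ref{s:extremal} we prove Theorem \ref{t:body} by examining a nearly extremal
counterexample. Extremality forces the singular integral and singular series to
be large. It also forces a small linear relation between any two points at which
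the exponential sum is large, and this is what controls the minor arcs. The idea
that an absence of small zeros imposes rigidity on such points goes back to
Birch and Davenport \cite{birch-dav}, who used it for real diagonal forms.

Theorem \ref{t:all} is proved in \S\ref{s:delta}. For odd $n$ the Kloosterman
refinement only recovers Schlickewei's exponent, and we obtain the extra saving
from the large sieve. The lower bounds for the local factors are established in
\S\ref{s:local}.

\begin{notation}
Implied constants may depend on $n$, and on any parameter shown as a subscript.
We write $\|\x\|$ for the Euclidean norm and $\La^*$ for the dual of a lattice
$\La$. The norm of a bilinear form is its operator norm. As usual
$e(t)=e^{2\pi it}$ and $e_q(t)=e(t/q)$.
\end{notation}

\section{Preliminaries}\label{s:prelim}

We begin with some standard facts from the geometry of numbers (see
\cite[Chapter VIII]{cassels-gn} and \cite[Chapter 3]{tv}). Let $\La$ be a
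lattice of rank $n$. For any bodies $\CC'\subseteq\CC$, covering $\CC$ by
translates of $\frac12\CC'$ gives
\begin{equation}\label{cover}
\#(\La\cap\CC')\gg\frac{\vol\CC'}{\vol\CC}\,\#(\La\cap\CC).
\end{equation}
Let $\mu_1\leq\cdots\leq\mu_n$ be the successive minima of $\La$ with respect to
$\CC$, and let $\mu_i^*$ be those of $\La^*$ with respect to the polar body. Then
\begin{equation}\label{minima}
\#(\La\cap\CC)\asymp\prod_i\max\{1,\mu_i^{-1}\},\qquad
\prod_i\mu_i\asymp\frac{\det\La}{\vol\CC},\qquad
\mu_i\mu_{n+1-i}^*\asymp1.
\end{equation}

Given a symmetric bilinear form $b$, we shall call a Euclidean lattice
\emph{zero-free} if $b(\x,\x)\neq 0$ for all of its non-zero vectors of length
at most $1$.

\begin{lemma}\label{l:det}
Let $\La_1\subseteq\La_2$ be lattices of equal rank, and let $b$ be a symmetric
bilinear form of rank $j$ with $b(\La_1,\La_2)\subseteq\Z$. Suppose that
$\La_1,\La_2$ are zero-free for Euclidean norms $\|\cdot\|_1,\|\cdot\|_2$,
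respectively, and that $|b(\x,\y)|\leq T\|\x\|_1\|\y\|_2$ for some $T>0$. Then
$$
{\det}_1\La_1\cdot{\det}_2\La_2\gg T^{-j}.
$$
\end{lemma}

\begin{proof}
By Minkowski's theorem, each $\La_i$ meets the radical of $b$ in a lattice of
determinant $\gg1$. The pairing induced on the two quotient lattices has a
non-zero integer determinant. Its modulus is at most $T^j$ times the product of
the determinants of the quotients.
\end{proof}

The next result is due to Schlickewei \cite{schl}; see also \cite{ss}. We
include the short argument, since we need it for possibly singular forms.

\begin{lemma}\label{l:schl}
Let $\La$ be a zero-free lattice of rank $n$, on which $b$ is integral and has
norm at most $T$, where $T\geq 1$. Let $m\geq\lfloor n/2\rfloor+2$, and suppose
that $b$ has at most $m$ eigenvalues of each sign. Then
$(\det\La)^{-1}\ll T^{m/2}$.
\end{lemma}

\begin{proof}
Let $d$ be the largest rank of a sublattice on which $b$ vanishes. The
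anisotropic part of the rational Witt decomposition is either definite or, by
Meyer's theorem, of dimension at most $4$. In both cases $n-d\leq m$. If $d=0$ or
$d=n$ the result follows from Lemma \ref{l:det}.

Otherwise choose such a sublattice $\Gamma$ of rank $d$ with least determinant.
Then $\det\Gamma\gg1$. Minkowski's theorem provides $\y\in\La$ whose component
$\z$ perpendicular to $\Gamma$ satisfies $0<\|\z\|^{n-d}\ll\det\La/\det\Gamma$.
For $\ma{v}=\x+u\y\in\Gamma\oplus\Z\y$ we have $b(\ma{v},\ma{v})=uL(\ma{v})$,
where $L$ is an integral linear form. It is non-zero by the maximality of $d$.
Writing $\ma{v}=\x'+u\z$ shows that $L(\ma{v})=b(2\x'+u\z,\z)$, so that $L$ has
norm at most $2T\|\z\|$. The kernel of $L$ is therefore a lattice of rank $d$, on
which $b$ vanishes, with determinant at most $2T\|\z\|^2\det\Gamma$. Hence
$2T\|\z\|^2\geq1$, and so $\det\La\gg T^{-(n-d)/2}$.
\end{proof}

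We now fix the setting for the circle method. A \emph{normalised pair}
$(\La,\A)$ consists of a lattice $\La\subset\R^n$ of rank $n$ and a matrix
$$
\A=T\,\mathrm{Diag}(\la_1,\ldots,\la_n),\qquad T\geq1,\qquad
1=|\la_1|\geq\cdots\geq|\la_n|,
$$
such that $b(\x,\y)=\A\x\cdot\y$ is integral on $\La$, and $\La$ is zero-free.
We put $Q(\x)=b(\x,\x)$ and $\Omega=(\det\La)^{-1}$. Let $g_1\mid\cdots\mid g_n$
be the elementary divisors of the map $\A:\La\to\La^*$. For each $l$, the Smith
normal form gives a splitting
\begin{equation}\label{smith}
\La=\La_0\oplus\La_1,\qquad \mathrm{rank}\,\La_1=l-1,\qquad
b(\La_0,\La)\subseteq g_l\Z.
\end{equation}

Fix a smooth function $w_0:\R\to[0,1]$, supported in $[-1/n,1/n]$ and equal to
$1$ on $[-1/(2n),1/(2n)]$. Let $w(\x)=w_0(x_1)\cdots w_0(x_n)$ and
$$
S(t):=\sum_{\x\in\La}w(\x)e(tQ(\x)).
$$
The origin is the only zero of $Q$ in $\La$ at which $w$ is non-zero. For coprime
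$a,q$, Poisson summation yields
\begin{equation}\label{poisson}
S\Big(\frac aq+\frac{\theta}{T}\Big)
=\Omega\sum_{\cc\in\La^*}G(a,q;\cc)I(\theta;\cc/q),
\end{equation}
where
\begin{align*}
G(a,q;\cc)&:=q^{-n}\sum_{\x\in\La/q\La}e_q(aQ(\x)+\cc\cdot\x),\\
I(\theta;\y)&:=\int_{\R^n}w(\x)e\Big(\theta\sum_i\la_ix_i^2-\y\cdot\x\Big)\dd\x.
\end{align*}
Let $\La(q)=\{\x\in\La:\A\x\in q\La^*\}$, so that
$\La(q)^*=\La^*+q^{-1}\A\La$. Translating $\x$ by elements of $\La(q)$ shows that
$G(a,q;\cc)=0$ unless $\cc\in q\La(q)^*$. On squaring the sum we also find that
\begin{equation}\label{gauss}
G(a,q;\cc)\ll\prod_i\Big(\frac{\gcd(q,g_i)}{q}\Big)^{1/2}.
\end{equation}
The integral is a product of one-dimensional integrals. The second derivative
test and integration by parts give
\begin{equation}\label{int}
I(\theta;\y)\ll_N\prod_i(1+|\theta\la_i|)^{-1/2}
\Big(1+\frac{|y_i|}{1+|\theta\la_i|}\Big)^{-N}.
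\end{equation}

Let $S_q(\cc)$ be the sum of $G(a,q;\cc)$ over the reduced residues $a$ modulo
$q$. It is multiplicative in $q$. We define
$$
\sJ:=\int_{\R}I(\theta;\ma{0})\dd\theta,\qquad
\sigma_p:=\sum_{k\geq0}S_{p^k}(\ma{0}),\qquad
\sS:=\sum_{q\geq1}S_q(\ma{0})=\prod_p\sigma_p.
$$
All of these converge absolutely if $\A$ has rank at least $5$, as it always will.
The following lower bounds are proved in \S\ref{s:local}.

\begin{pro}\label{p:local}
Let $(\La,\A)$ be a normalised pair, with $\A$ of rank at least $5$.
\begin{enumerate}
\item[(i)] If $\max\la_i\geq\tau$ and $\min\la_i\leq-\tau$, where $\tau>0$, then
$\sJ\gg\tau^n$.
\item[(ii)] For every prime $p$ we have $\sigma_p\geq p^{-n(2v+3)}$, where
$v=v_p(g_5)$.
\item[(iii)] If $p\nmid 2g_3$ then $\sigma_p\geq1-1/p$.
\end{enumerate}
\end{pro}

\section{An extremal approach to Theorem \ref{t:body}}\label{s:extremal}

Fix $m$. We shall call $(\La,b,\CC,T)$ \emph{admissible} if it satisfies the
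hypotheses of Theorem \ref{t:body}, with $\La$ of any rank up to $n$. In this
case $(2T)^{-1/2}\CC$ contains no non-zero lattice point, and so \eqref{cover}
gives
\begin{equation}\label{trivial}
\#(\La\cap\CC)\ll T^{n/2}.
\end{equation}
This proves the theorem for $n\leq m$. We may therefore assume that $n>m$, so
that $m\geq13$. By induction we may also assume the theorem for all smaller ranks.

Given $T_0\geq1$, let $K$ be the supremum of $T^{-m/2}\#(\La\cap\CC)$ over all
admissible quadruples with $T\leq T_0$. It is finite by \eqref{trivial}. We shall
derive a contradiction when $K$ is sufficiently large in terms of $n$. No implied
constant will depend on $K$ or $T_0$, so this will prove the theorem.

\subsection{Passage to a normalised pair}

\begin{lemma}\label{l:extremal}
There is a normalised pair with $T\leq T_0$ such that:
\begin{enumerate}
\item[(i)] $\Omega\asymp KT^{m/2}$, and $\La$ has $\asymp\Omega$ points in the
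unit ball;
\item[(ii)] every non-zero vector of $\La^*$ has length $\gg K$;
\item[(iii)] $|\la_{m+1}|=1$ and $g_5\ll1$;
\item[(iv)] $\sS\sJ\gg1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an admissible quadruple with $T\leq T_0$ and
$\#(\La\cap\CC)\geq\frac12KT^{m/2}$. It has rank $n$, since $K$ is large. By
John's theorem and \eqref{cover}, we lose only a constant factor on replacing
$\CC$ by a suitable inscribed ellipsoid. Choose coordinates in which this is the
unit ball and $b$ is diagonal, with entries $a_i$ satisfying
$T\geq|a_1|\geq\cdots\geq|a_n|$.

Put $T'=\max\{1,|a_{m+1}|\}$. Whenever $|a_i|>T'$, shrink the $i$th axis by the
factor $(T'/|a_i|)^{1/2}$. At most $m$ axes are affected, so the new ellipsoid
contains $\gg KT'^{m/2}$ lattice points. It is admissible with parameter $T'$.
Thus $T'$ is large by \eqref{trivial}, and so $T'=|a_{m+1}|$. After rescaling the
coordinates and writing $T$ for $T'$, we have a normalised pair with
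$|\la_{m+1}|=1$, which has $\asymp KT^{m/2}$ lattice points in the unit ball.

Apply the induction hypothesis in the hyperplane spanned by vectors attaining the
first $n-1$ successive minima. By \eqref{minima} we deduce that $\mu_n\ll1/K$.
Parts (i) and (ii) now follow from \eqref{minima}.

Next put $g=g_5$, which is non-zero, and take $l=5$ in \eqref{smith}. The form
$b/g$ is integral on $\La_0\oplus g\La_1$, which has index $g^4$. If $g\leq T$,
the definition of $K$ gives
$$
\Omega g^{-4}\ll K(T/g)^{m/2}.
$$
If $g>T$ the same bound follows from Lemma \ref{l:det}, because $b$ has rank
greater than $m$. Since $m/2>4$, we conclude from (i) that $g\ll1$.

Both signs occur among $\la_1,\ldots,\la_{m+1}$, so that $\sJ\gg1$ by Proposition
\ref{p:local}(i). By \eqref{gauss} we have $S_q(\ma{0})\ll q^{-3/2}$, whence
$\sigma_p=1+O(p^{-3/2})$. Using Proposition \ref{p:local}(ii) for the small
primes, we obtain $\sS\gg1$.
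\end{proof}

We work with this pair for the rest of the section.

\subsection{Large values of $S(t)$}

Define
$$
\RR(t):=\{\x\in\La:~\|\x\|\leq\tfrac12,~\dist(t\A\x,\La^*)\leq\tfrac12\},\qquad
\nu(t):=\Omega^{-1}\#\RR(t).
$$
The function $\nu$ has period $1$. For $\x\in\RR(t)$, Lemma \ref{l:extremal}(ii)
shows that only one point of $\La^*$ lies within $\frac12$ of $t\A\x$. We need a
familiar form of Weyl's inequality (compare G\"otze \cite{gotze}).

\begin{lemma}\label{l:weyl}
We have $S(t)\ll\Omega\,\nu(2t)^{1/2}$.
\end{lemma}

\begin{proof}
We square the sum and apply Poisson summation to the inner variable. This gives
\begin{align*}
|S(t)|^2&\leq\sum_{\x\in\La}\Big|\sum_{\z\in\La}w(\z+\x)w(\z)e(2t\A\x\cdot\z)\Big|\\
&\ll\Omega\sum_{\x\in\La,\ \|\x\|\leq2}\ \sum_{\y\in\La^*}(1+\|\y-2t\A\x\|)^{-3n}.
\end{align*}
The pairs $(\x,\y-2t\A\x)$ form a lattice of rank $2n$. For $Y\geq1$, it follows
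from \eqref{cover} that $O(Y^{2n}\#\RR(2t))$ of them have both components of
length at most $Y$. A dyadic summation completes the proof.
\end{proof}

The next result is the heart of the argument.

\begin{lemma}\label{l:relation}
There is a constant $C>0$, depending only on $n$, with the following properties.
\begin{enumerate}
\item[(i)] If $\nu(t)>C/K$, then there are integers $q\geq1$ and $a$ such that
$$
q+T|qt-a|\leq C\nu(t)^{-2/m}.
$$
\item[(ii)] For any $t_1,t_2\in\R$ there is a non-zero $(k_0,k_1,k_2)\in\Z^3$
such that
$$
|k_1|+|k_2|+T|k_0+k_1t_1+k_2t_2|\leq C\big(\nu(t_1)\nu(t_2)\big)^{-2/25}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We treat both parts together, taking $k\in\{1,2\}$ and $t_1,\ldots,t_k\in\R$.
Let $\RR=\bigcap_j\RR(t_j)$ and $\nu=\prod_j\nu(t_j)$. We first claim that
\begin{equation}\label{common}
\#\RR\gg\nu\Omega.
\end{equation}
Only the case $k=2$ needs comment. The sumset $\RR(t_1)+\RR(t_2)$ has $O(\Omega)$
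elements, so one of them has $\gg\nu\Omega$ representations. Subtracting a fixed
representation gives $\gg\nu\Omega$ vectors $\x\in\La$ with $\|\x\|\leq1$ and
$\dist(t_j\A\x,\La^*)\leq1$ for $j=1,2$. We now halve these bounds by applying
\eqref{cover} to the lattice of triples $(\x,\y_1-t_1\A\x,\y_2-t_2\A\x)$. This
proves \eqref{common}.

Let $\Gamma$ be the lattice generated by $\RR$, and let $\DD$ be the convex hull
of $\RR$. Thus $\DD$ is a body in $\Gamma\otimes\R$, contained in the unit ball.
For $\x\in\RR$ let $\y_j(\x)\in\La^*$ be the point nearest to $t_j\A\x$. If
$\x,\x'\in\RR$, then the integers $\y_j(\x)\cdot\x'$ and $\x\cdot\y_j(\x')$ both
lie within $\frac14$ of $t_jb(\x,\x')$, and so they are equal. Their common value
therefore respects linear relations in either variable. Hence it extends to an
integral bilinear form $b_j$ on $\Gamma$.

Write $\ma{b}=(b,b_1,\ldots,b_k)$, and consider the norm
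$$
F(u,v_1,\ldots,v_k):=\max\{|u|/T,\ |t_1u-v_1|,\ldots,|t_ku-v_k|\}
$$
on $\R^{k+1}$. By convexity in each variable we have
\begin{equation}\label{Fb}
F(\ma{b}(\x,\x'))\leq\tfrac14\qquad(\x,\x'\in\DD).
\end{equation}
Let $\mu_1\leq\cdots\leq\mu_{k+1}$ be the successive minima of $\Z^{k+1}$ for $F$.
It is clear from the definition of $F$ and \eqref{minima} that
\begin{equation}\label{mu}
\mu_1\geq1/T,\qquad\mu_{k+1}\leq1,\qquad\mu_1\cdots\mu_{k+1}\asymp1/T.
\end{equation}
Let $\z_0=(q,a_1,\ldots,a_k)$ attain $\mu_1$, with $q\geq0$.

Put $\RR'=\Gamma\cap\mu_2^{1/2}\DD$, and let $\Gamma'$ be the lattice that it
generates. By \eqref{cover} and \eqref{common} we have
\begin{equation}\label{shrunk}
\#\RR'\gg\mu_2^{n/2}\nu KT^{m/2}.
\end{equation}
For $\x,\x'\in\RR'$, the integer vector $\ma{b}(\x,\x')$ has norm less than
$\mu_2$, by \eqref{Fb}. It is therefore a multiple of $\z_0$. Thus
$\ma{b}=b'\z_0$ on $\Gamma'$, for an integral bilinear form $b'$. If
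$\Gamma'\neq\{\ma{0}\}$ then $q\neq0$, since $\La$ is zero-free, and $b'=b/q$.
Let $\DD'$ be the section of $\DD$ by the span of $\Gamma'$. By \eqref{Fb}, both
\begin{equation}\label{two}
(\Gamma',b',\mu_2^{1/2}\DD',\mu_2/\mu_1)\quad\text{and}\quad
(\Gamma',b',\DD',1/\mu_1)
\end{equation}
are admissible, and their last entries lie in $[1,T]$. The first of them gives
$\#\RR'\ll K'(\mu_2/\mu_1)^{m/2}$, where $K'=K$ if $\Gamma'$ has rank $n$, and
$K'=1$ otherwise. This bound is trivial if $\Gamma'=\{\ma{0}\}$. Comparison with
\eqref{shrunk} shows that
\begin{equation}\label{key}
\nu\ll\frac{K'}{K}\,\mu_2^{(m-n)/2}(T\mu_1)^{-m/2}.
\end{equation}

Suppose that $k=2$. Then $(T\mu_1)^{-1}\asymp\mu_2\mu_3$. Since $n\leq2m$ and
$3m-n\geq25$, we obtain
$$
\nu\ll\mu_2^{m-n/2}\mu_3^{m/2}\leq\mu_3^{(3m-n)/2}\leq\mu_3^{25/2}.
$$
The expression on the left of (ii) is the norm dual to $F$. Its first minimum is
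$\asymp1/\mu_3$ by \eqref{minima}, and this proves (ii).

Suppose that $k=1$. Then $(T\mu_1)^{-1}\asymp\mu_2$, and \eqref{key} gives
$\nu\ll K'/K$. The hypothesis of (i) therefore forces $\Gamma'$ to have rank $n$.
All of its successive minima with respect to $\mu_2^{1/2}\DD$ are at most $1$, so
that
$$
\#(\Gamma'\cap\DD)\gg\mu_2^{-n/2}\#\RR'\gg\nu KT^{m/2}.
$$
By the second quadruple in \eqref{two}, the left side is at most $K\mu_1^{-m/2}$.
Hence $T\mu_1\ll\nu^{-2/m}$, and $\z_0$ provides the approximation in (i).
\end{proof}

\begin{lemma}\label{l:level}
For $0<v\leq1$ we have $\meas\{t\in\R/\Z:\nu(t)\geq v\}\ll v^{-12/25}T^{-1}$.
\end{lemma}

\begin{proof}
Call this set $E$, and put $Y=Cv^{-4/25}$. We must show that $\meas E\ll Y^3/T$,
and we may assume that $Y<T$. Let $E_0$ be the set of $t$ for which
$\dist(kt,\Z)\leq Y/T$ for some integer $1\leq k\leq Y$. Its measure is
$O(Y^2/T)$, so we may suppose that there exists $t_1\in E\setminus E_0$.

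For each $t_2\in E$, Lemma \ref{l:relation}(ii) gives integers
$|k_1|,|k_2|\leq Y$ such that $\dist(k_1t_1+k_2t_2,\Z)\leq Y/T$. They are not
both zero, since $Y<T$. Moreover $k_2\neq0$, since $t_1\notin E_0$. Each of the
$O(Y^2)$ possible pairs therefore confines $t_2$ to a set of measure $O(Y/T)$.
\end{proof}

\subsection{Derivation of Theorem \ref{t:body}}

Let $P$ be a large constant, and suppose that $K$ is large in terms of $P$. Then
so is $T$, by \eqref{trivial}. Let $\mathfrak{M}\subset\R/\Z$ be the union of the
disjoint arcs $|t-a/q|\leq P/T$, with $q\leq P$ and $\gcd(a,q)=1$.

For $t\notin\mathfrak{M}$, Lemma \ref{l:relation}(i) shows that $\nu(2t)\leq v_0$,
where $v_0\ll K^{-1}+P^{-m/2}$. We split this set dyadically according to the
size of $\nu(2t)$. Since $\frac12-\frac{12}{25}=\frac1{50}$, Lemmas \ref{l:weyl}
and \ref{l:level} give
$$
\int_{t\notin\mathfrak{M}}|S(t)|\dd t\ll\Omega T^{-1}v_0^{1/50}.
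$$

On $\mathfrak{M}$ we use \eqref{poisson}. By \eqref{int} and Lemma
\ref{l:extremal}(ii), the terms $\cc\neq\ma{0}$ contribute $O_P(\Omega/K)$ to
$S(t)$. Lemma \ref{l:extremal}(iii) gives $S_q(\ma{0})\ll q^{-3/2}$ and
$I(\theta;\ma{0})\ll(1+|\theta|)^{-3/2}$. As $\int_0^1S(t)\dd t=1$, we deduce that
$$
\frac{T}{\Omega}=\sS\sJ+O(P^{-1/2})+O_P(K^{-1})
+O\big((K^{-1}+P^{-m/2})^{1/50}\big).
$$
The left side is $O(1/K)$, whereas $\sS\sJ\gg1$. This is impossible once $P$, and
then $K$, are sufficiently large. Theorem \ref{t:body} follows.

\section{The delta method and Theorem \ref{t:all}}\label{s:delta}

Let $n\geq6$, and let $Q_0$ be an integral form of signature $(r,s)$, with
$s\leq r\leq s+2$. Let $\A_0$ be its matrix, with determinant $\Delta$ and
operator norm $H\asymp\|Q_0\|$. Put
$$
\gamma:=\begin{cases}
(n+3)/4, & \text{if $n$ is odd,}\\
n(n+2)/(4n-4), & \text{if $n$ is even,}
\end{cases}
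\qquad\alpha:=\frac{\gamma}{n},\qquad l:=\Big\lfloor\frac n2\Big\rfloor.
$$
Then $\beta(r,s)=\gamma/(n-2\gamma)$. We also have $\gamma\geq\frac{12}5$,
$\frac14<\alpha\leq\frac25$ and $l\geq3$.

For a small $\eta>0$, define $X$ and $T$ by
$$
T=HX^2,\qquad X^n=T^{\gamma-\eta}.
$$
Thus $X$ is a power of $H$ with exponent strictly less than $\beta(r,s)$. Suppose
that $Q_0$ has no integer zero with $0<\|\x\|\leq X$. It suffices to obtain a
contradiction when $\eta$ is small in terms of $n$, and $T$ is large. We shall
write $A\lesssim B$ to mean that $A\ll_\eta T^{C\eta}B$, for some $C$ depending
only on $n$.

Choose an orthogonal matrix $\ma{R}$ that diagonalises $\A_0$, with the
eigenvalues in order of decreasing modulus. Then $\La=X^{-1}\ma{R}^T\Z^n$ and
$\A=X^2\ma{R}^T\A_0\ma{R}$ form a normalised pair, with $\Omega=T^{\gamma-\eta}$.
For $\cc\in\La^*$ we put
$$
\hat{\cc}:=X^{-1}\ma{R}\cc\in\Z^n,\qquad
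Q^*(\cc):=\hat{\cc}^T\mathrm{adj}(\A_0)\hat{\cc}.
$$

\subsection{A reduction argument}

Our pair nearly attains Schlickewei's bound. This limits how degenerate it can be
at any place.

\begin{lemma}\label{l:stable}
We have $|\la_l|\gtrsim1$, $g_l\lesssim1$ and $\sS\sJ\gtrsim1$.
\end{lemma}

\begin{proof}
Suppose that $\La'\subseteq\La$ has finite index and that $b/g$ is integral on
$\La'$. Suppose also that $b$ has norm at most $T'$ for some Euclidean norm
$\|\cdot\|'\geq\|\cdot\|$. We claim that
\begin{equation}\label{apriori}
({\det}'\La')^{-1}\ll(T'/g)^{\gamma}.
\end{equation}
If $T'<g$ this follows from Lemma \ref{l:det}, since $\gamma\leq n/2$. Otherwise,
for odd $n$, it is Lemma \ref{l:schl} with $m=(n+3)/2$. For even $n$ we apply
that lemma with $m=n/2+1$ to a sublattice of rank $n-1$ and determinant
$\ll({\det}'\La')^{(n-1)/n}$.

Let $j=\lceil2\gamma\rceil$, so that $\max\{r,l\}<j\leq n$. On shrinking the
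first $j-1$ axes of the unit ball by $|\la_j|^{1/2}$, we deduce from
\eqref{apriori} that $\Omega|\la_j|^{(j-1)/2}\ll(T|\la_j|)^\gamma$. Since
$j-1<2\gamma$, it follows that $|\la_j|\gtrsim1$. Both signs occur among
$\la_1,\ldots,\la_j$, and so $\sJ\gtrsim1$ by Proposition \ref{p:local}(i).

Next we observe that an integral lattice of rank $N$ has a sublattice of index at
most $g^{(N+2)/2}$ on which the bilinear form is divisible by $g$. By iteration
it is enough to treat a prime $g=p$. Let $W\subseteq\mathbb{F}_p^N$ be a maximal
subspace on which the form vanishes. Then $b(\x,\x)$ is anisotropic on
$W^\perp/W$. This quotient has dimension at most $2$, by Chevalley's theorem, and
so $\dim W\geq(N-2)/2$, as required. We apply the observation to $\La_1$ in
\eqref{smith}. Then \eqref{apriori} gives
$\Omega g_l^{-(l+1)/2}\ll(T/g_l)^\gamma$. Since $(l+1)/2<\gamma$, we obtain
$g_l\lesssim1$.

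Finally, put
$$
g=\prod_{p\mid2g_3}p^{v_p(g_5)},\qquad
g'=\prod_{p\mid2g_3}p^{\lceil v_p(g_5)/2\rceil}.
$$
Then $g'^2\leq2g_3g\lesssim g$. In the splitting \eqref{smith} for $g_5$, the
form $b/g$ is integral on $\La_0\oplus g'\La_1$, which has index
$g'^4\lesssim g^2$. Since $\gamma>2$, we deduce from \eqref{apriori} that
$g\lesssim1$. Proposition \ref{p:local}(ii) and (iii) now give
$\prod_{p\mid2\Delta}\sigma_p\gtrsim1$. For the other primes we have
$\sigma_p\geq1-1/p$, and also $\sigma_p=1+O(p^{-2})$ by \eqref{gauss}. Hence
$\sS\gtrsim1$.
\end{proof}

\subsection{Setting up the circle method}

We use the delta symbol of Duke, Friedlander and Iwaniec \cite{dfi}, in the form
given by Heath-Brown \cite[Theorem 1]{hb}. There is a smooth function $h$ on
$(0,\infty)\times\R$, vanishing when $z>\max\{1,2|y|\}$, and a constant
$c_T=1+O(T^{-1})$, such that
$$
\frac{c_T}{T}\sum_{q\geq1}\ \sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}e_q(ak)\,
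h\Big(\frac{q}{\sqrt T},\frac kT\Big)
$$
is $1$ for $k=0$, and is $0$ for all other integers $k$. Here $(z,y)$ denotes the
argument of $h$.

Fix a smooth function $\psi\geq0$, supported in $[-2,2]$ and equal to $1$ on
$[-1,1]$. For $0<z\leq2$ and $|y|\leq2$, it follows from
\cite[Lemmas 5 and 9]{hb} that
$$
\partial_z^i\partial_y^jh(z,y)\ll_{i,j}z^{-1-i-j}\min\{1,(z/|y|)^3\},\qquad
\int\psi(y)h(z,y)\dd y=1+O(z).
$$
Put $p_z(\theta)=\int\psi(y)h(z,y)e(-\theta y)\dd y$. Integration by parts and
the estimate $e(-\theta y)=1+O(|\theta y|)$ show, respectively, that
\begin{equation}\label{pz}
|p_z(\theta)|+z|\partial_zp_z(\theta)|\ll_N(1+z|\theta|)^{-N},\qquad
p_z(\theta)=1+O(z(1+|\theta|)).
\end{equation}
We have $|Q(\x)|\leq T$ on the support of $w$. Fourier inversion and
\eqref{poisson} therefore give
\begin{equation}\label{delta}
\frac{T}{c_T\Omega}=\sum_{\cc\in\La^*}\sum_{q\leq2\sqrt T}S_q(\cc)
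\int_\R p_{q/\sqrt T}(\theta)I(\theta;\cc/q)\dd\theta.
\end{equation}

Write $q=q_1q_2$, where $\gcd(q_1,2\Delta)=1$ and $q_2$ is composed of primes
dividing $2\Delta$. We divide the pairs $(q,\theta)$ into \emph{blocks}. In each
block $q_2$ is fixed, and
$$
U\leq q_1<2U,\qquad\Theta\leq1+|\theta|<2\Theta,
$$
for some $U,\Theta\in\{1,2,4,\ldots\}$. To a block we attach the quantities
$$
P:=Uq_2\Theta,\qquad P_i:=\frac{Uq_2(1+\Theta|\la_i|)}{\gcd(q_2,g_i)},\qquad
\Pi:=P_1\cdots P_n.
$$
In view of Lemma \ref{l:stable}, we have
\begin{equation}\label{Pi}
2P\geq P_1\geq\cdots\geq P_n\geq U,\qquad P_l\gtrsim P.
\end{equation}
Since $|\Delta|\leq T^n$, there are $O_\ve((RT)^\ve)$ blocks with $P\leq R$.

Consider first the term $\cc=\ma{0}$. By \eqref{gauss}, \eqref{int} and
\eqref{Pi}, the total mass of $|S_q(\ma{0})I(\theta;\ma{0})|$ on any block is
$$
\ll PU\Pi^{-1/2}\lesssim P^{1-l/2}U^{1-(n-l)/2}\leq P^{-1/2}.
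$$
Thus the blocks with $P>T^{1/4}$ contribute $\lesssim T^{-1/8}$, both to
\eqref{delta} and to $\sS\sJ$. In the other blocks
$p_{q/\sqrt T}(\theta)=1+O(T^{-1/4})$. Hence the term $\cc=\ma{0}$ differs from
$\sS\sJ$ by $\lesssim T^{-1/8}$. The other terms are covered by the following
result.

\begin{pro}\label{p:error}
There exists $\delta_0>0$, depending only on $n$, such that the terms
$\cc\neq\ma{0}$ contribute $\lesssim T^{-\delta_0}$ to \eqref{delta}.
\end{pro}

The left side of \eqref{delta} is $O(T^{-1})$. Proposition \ref{p:error}
therefore gives $\sS\sJ\lesssim T^{-\min\{\delta_0,1/8\}}$. This contradicts Lemma
\ref{l:stable} for small $\eta$ and large $T$, and so Theorem \ref{t:all} follows.
The rest of this section is devoted to the proposition.

\subsection{Counting the frequencies}

By \eqref{pz} and \eqref{int}, the blocks with $P>T^{1/2+\eta}$ contribute
$O_\eta(T^{-1})$. There are $\lesssim1$ other blocks, and we fix one of them.
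Introduce the lattice $\Gamma=U\La(q_2)$, and the mutually dual norms
$$
\|\x\|_\Theta^2=\sum_i(1+\Theta|\la_i|)^2x_i^2,\qquad
\|\y\|_*^2=\sum_i(1+\Theta|\la_i|)^{-2}y_i^2.
$$
The factor $S_{q_2}(\cc)$ vanishes unless $\cc\in Uq_2\Gamma^*$. By \eqref{int}
we may therefore restrict $\cc$ to the set
$$
\FF:=\{\cc\in Uq_2\Gamma^*:~\|\cc\|_*\leq T^\eta Uq_2\},
$$
with a further error $O_\eta(T^{-1})$. Every $\cc\in\FF$ satisfies
$\|\cc\|\leq2T^\eta P$. Let $Z=\#\FF-1$, which we may assume to be positive, and
put
$$
\Phi:=PZ\Pi^{-1/2}.
$$

\begin{lemma}\label{l:count}
There is an integer $k$, with $1\leq k\leq n$, such that
\begin{align}
Z&\lesssim P_1\cdots P_kX^{-k},\label{Z}\\
\Phi&\lesssim T^{1/4-\alpha}P(P_{k+1}\cdots P_n)^{-1/2},\label{Phi1}\\
\Phi&\lesssim T^{(n+2)/4-\gamma}(P/\sqrt T)^{k+1-n/2}.\label{Phi2}
\end{align}
\end{lemma}

\begin{proof}
Let $\mu_j^*$ be the successive minima of $\Gamma^*$ for $\|\cdot\|_*$, and let
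$k$ be the number of these that are at most $T^\eta$. By \eqref{minima} we have
$Z\lesssim(\mu_1^*\cdots\mu_k^*)^{-1}$.

Put $f_j=q_2/\gcd(q_2,g_j)$, so that $f_{j+1}\mid f_j$. There is a basis
$\ma{u}_j$ of $\La^*$ such that the vectors $\ma{u}_j/(Uf_j)$ form a basis of
$\Gamma^*$. Now $\La^*$ is a rotation of $X\Z^n$. Hence the exterior product of
any $k$ independent vectors of $\Gamma^*$ has Euclidean length at least
$X^k/(U^kf_1\cdots f_k)$. For vectors attaining the first $k$ minima, this length
is at most $\prod_{j\leq k}\mu_j^*(1+\Theta|\la_j|)$. This proves \eqref{Z}. We
deduce \eqref{Phi1} on noting that $P_j^{1/2}/X\lesssim T^{1/4-\alpha}$.

For the last bound we use the absence of small zeros. Let $V$ be the span of
vectors attaining the first $n-k$ minima of $\Gamma$ for $\|\cdot\|_\Theta$. Let
$D_1,E_1$ be the determinants of $\Gamma\cap V$ and $\Gamma/(\Gamma\cap V)$ for
this norm. Let $D_2,E_2$ be the determinants of $\La\cap V$ and $\La/(\La\cap V)$
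for $\|\cdot\|$. Then
$$
D_1E_1=\Pi/\Omega,\qquad D_2E_2=1/\Omega,
$$
and \eqref{minima} gives $Z\lesssim E_1$. Since $Uq_2\La\subseteq\Gamma$ and
$\|\cdot\|_\Theta\leq2\Theta\|\cdot\|$, we also have $E_1\ll P^kE_2$.

The form $b/(Uq_2)$ is integral on $\Gamma\times\La$, and it is bounded by
$(T/P)\|\x\|_\Theta\|\y\|$. As $T/P\geq1$, Lemma \ref{l:det} gives
$D_1D_2\gg(P/T)^{n-k}$. Thus
$$
\frac{Z^2}{\Pi}\lesssim\frac{P^kE_1E_2}{\Pi}=\frac{P^k}{\Omega^2D_1D_2}
\ll\frac{T^{n-k}P^{2k-n}}{\Omega^2},
$$
which yields \eqref{Phi2}.
\end{proof}

We turn to the sum over $q_1$. When $\gcd(q,2\Delta)=1$, completing the square
gives
\begin{equation}\label{explicit}
G(a,q;\cc)=\epsilon_q^nq^{-n/2}\Big(\frac{a^n\Delta}{q}\Big)
e_q\big(-\overline{4a\Delta}\,Q^*(\cc)\big),
\end{equation}
where $\epsilon_q$ is $1$ or $i$ according as $q\equiv1$ or $3\pmod4$. For even
$n$ the sum over $a$ is a Ramanujan sum, and so
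$|S_q(\cc)|\leq q^{-n/2}\gcd(q,Q^*(\cc))$.

For odd $n$, define the multiplicative function $f_{\cc}(q)=q^{(n-1)/2}S_q(\cc)$
when $\gcd(q,2\Delta)=1$, and $f_{\cc}(q)=0$ otherwise. For $p\nmid2\Delta$, it
follows from \eqref{explicit} that
\begin{equation}\label{fc}
f_{\cc}(p)=\Big(\frac{(-1)^{(n-1)/2}Q^*(\cc)}{p}\Big),\qquad
|f_{\cc}(p^j)|\leq p^{j/2},
\end{equation}
and that $f_{\cc}(p^j)=0$ if $j\geq2$ and $p\nmid Q^*(\cc)$. In particular
$|f_{\cc}(q)|$ is at most the square root of the square-full part of $q$, whence
\begin{equation}\label{fc-av}
\sum_{q\leq x}|f_{\cc}(q)|\ll x\log2x.
\end{equation}

Let $Z_0$ be the number of non-zero $\cc\in\FF$ with $Q^*(\cc)=0$. Let
$\mathcal{E}$ be the modulus of the contribution of our block and the non-zero
$\cc\in\FF$. On using \eqref{gauss} for the modulus $q_2$, together with
\eqref{int}, we find that
\begin{equation}\label{E}
\mathcal{E}\lesssim\begin{cases}
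\Phi+PUZ_0\Pi^{-1/2}, & \text{if $n$ is even,}\\
U^{1/2}\Phi, & \text{if $n$ is odd.}
\end{cases}
\end{equation}
In both cases $\mathcal{E}\lesssim U\Phi$. If $k\leq l-2$, then \eqref{Pi} and
\eqref{Phi1} give
$$
\mathcal{E}\lesssim T^{1/4-\alpha}U^{1-(n-l)/2}\leq T^{1/4-\alpha},
$$
which is satisfactory. We assume from now on that $k\geq l-1$.

\subsection{The case of even $n$}

Here $k+1-n/2\geq0$ and $\gamma-\alpha=(n+2)/4$. Hence \eqref{Phi2} gives
$\Phi\lesssim T^{-\alpha}\leq1/X$. Put $\delta=1/(40n)$. If $U\leq XT^{-\delta}$
then $\mathcal{E}\lesssim T^{-\delta}$, so we may suppose that $U>XT^{-\delta}$.
It then follows from \eqref{Pi} and \eqref{Z} that
$\#\FF\lesssim T^{n\delta}\Pi X^{-n}$.

We estimate $Z_0$ in two ways. There are $\asymp(1+U/X)^n$ vectors $\y\in\La^*$
with $\|\y\|\leq U$. As $\cc$ runs over $\FF$, the points $\cc'=\cc+q_2\y$ lie in
a set of size $O(\#\FF)$, by \eqref{cover}. For a given $\cc'$, the equation
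$Q^*(\cc'-q_2\y)=0$ holds for $O((1+U/X)^{n-1})$ of these $\y$. Counting pairs,
we obtain
$$
Z_0\ll\frac XU\,\#\FF\lesssim T^{n\delta}\,\frac{\Pi}{UX^{n-1}}.
$$
On the other hand, Heath-Brown \cite[Theorem 2]{hb-density} has shown that an
integral quadratic form of rank at least $3$ has $O_\ve(B^{n-2+\ve})$ integer
zeros of size at most $B$, uniformly in its coefficients. Hence
$Z_0\lesssim T^{n\delta}(P/X)^{n-2}$. The geometric mean of the two bounds gives
$$
PUZ_0\Pi^{-1/2}\lesssim T^{n\delta}U^{1/2}P^{n/2}X^{3/2-n}
\lesssim T^{n\delta+\alpha/2-1/4}\leq T^{-1/40}.
$$
By \eqref{E}, this proves Proposition \ref{p:error} for even $n$.

\subsection{The case of odd $n$}

Now $k\geq(n-3)/2$, and \eqref{Phi2} and \eqref{E} give
\begin{equation}\label{odd}
\mathcal{E}\lesssim(U/P)^{1/2}(P/\sqrt T)^{k-(n-3)/2}.
\end{equation}
If $k=(n-3)/2$, then $n-k\geq3$, and \eqref{Phi1} also gives
$\mathcal{E}\lesssim T^{1/4-\alpha}P/U$. Together the two bounds show that
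$\mathcal{E}^3\lesssim T^{1/4-\alpha}$, which is satisfactory. For larger $k$, it
follows from \eqref{odd} that $\mathcal{E}\lesssim(U/\sqrt T)^{1/2}$.

Put $\omega=1/(300n)$ and $\delta=\omega/(2n)$. It remains to treat the blocks
with $U>T^{1/2-\delta}$, for which we need cancellation in the sum over $q_1$.
Every $\cc\in\FF$ has $\|\hat{\cc}\|\leq Y:=2T^{1/2+2\eta}/X$. Note that
$Y\geq T^{1/7}$, since $\alpha\leq5/14$, and that $Y^n\lesssim T^{(n-3)/4}$. Define
$$
M(\cc):=\max_{x\leq2\sqrt T}\Big|\sum_{q\leq x}f_{\cc}(q)\Big|.
$$

\begin{lemma}\label{l:sieve}
We have $\sum_{\|\hat{\cc}\|\leq Y}M(\cc)\lesssim Y^nT^{1/2-\omega}$.
\end{lemma}

\begin{proof}
We always have $M(\cc)\lesssim\sqrt T$, by \eqref{fc-av}. This deals with the
$O(Y^{n-1})$ vectors for which $Q^*(\cc)=0$. For the others write
$(-1)^{(n-1)/2}Q^*(\cc)=Dz^2$, with $D$ square-free. Let $\chi_D$ be the
primitive character attached to $\Q(\sqrt D)$, which is trivial if $D=1$. Its
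conductor is at most $T^n$, and it determines $D$.

Call a primitive character $\chi$ of conductor at most $T^n$ \emph{exceptional}
if
$$
\Big|\sum_{u\leq y}\chi(u)\Big|>yT^{-\omega}
$$
for some $y\in[T^{1/4},T]$. We count these by Linnik's device of applying the
large sieve to a high power. At the cost of a factor $2$ in the inequality, we may
confine $y$ to $O(T^\omega\log T)$ points in geometric progression. For each such
$y$ we have $y^{8n}\geq T^{2n}$. The large sieve \cite[Theorem 7.13]{ik} and the
divisor bound therefore give
$$
\sum_\chi\Big|\sum_{u\leq y}\chi(u)\Big|^{16n}\lesssim(T^{2n}+y^{8n})y^{8n}\ll y^{16n}.
$$
Hence there are $\lesssim T^{17n\omega}$ exceptional characters.

We claim that each value of $D$ arises from $\lesssim Y^{n-1}$ vectors. After a
unimodular change of variables with bounded entries, the coefficient $a$ of
$\hat c_1^2$ in $Q^*$ is non-zero. Then
$aQ^*(\cc)=L^2-R(\hat c_2,\ldots,\hat c_n)$, where $L$ is an integral linear form
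involving $\hat c_1$, and $R$ is a non-zero integral quadratic form. There are
$O(Y^{n-1})$ vectors with $R=0$. For any other choice of
$\hat c_2,\ldots,\hat c_n$, we must solve
$$
L^2-(-1)^{(n-1)/2}aDz^2=R\neq0
$$
in integers $L,z$ of size $T^{O(1)}$. The usual divisor bound in $\Z$, or in a
quadratic field, shows that there are $\lesssim1$ solutions. This proves the
claim. Since $17n\omega-1/7<-\omega$, the exceptional characters make a
satisfactory contribution.

Finally, suppose that $\chi_D$ is not exceptional, and write
$f_{\cc}=\chi_D*\varphi$ as a Dirichlet convolution. For
$p\nmid2\Delta Q^*(\cc)$, the Euler factor of $\varphi$ is $1-p^{-2s}$, as a
function of the complex variable $s$. At each of the other primes, \eqref{fc}
gives $\sum_j|\varphi(p^j)|p^{-3j/4}\ll1$. Thus
$\sum_d|\varphi(d)|d^{-3/4}\lesssim1$. For $x\leq2\sqrt T$ we deduce that
$$
\Big|\sum_{q\leq x}f_{\cc}(q)\Big|
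\leq\sum_{d\leq x}|\varphi(d)|\Big(\frac{x}{d}\,T^{-\omega}
+\Big(\frac xd\Big)^{3/4}T^{1/16}\Big)\lesssim T^{1/2-\omega},
$$
where the second term accounts for the range $x/d<T^{1/4}$. This completes the
proof of the lemma.
\end{proof}

In our block we have $q_2\Theta\lesssim T^\delta$. Fix $\theta$ and $\cc\in\FF$,
and let
$$
W(u)=u^{(1-n)/2}p_{uq_2/\sqrt T}(\theta)I\big(\theta;\cc/(uq_2)\big).
$$
Both $I(\theta;\y)$ and its gradient in $\y$ are bounded. Hence \eqref{pz} gives
$|W(u)|+u|W'(u)|\lesssim U^{(1-n)/2}\Theta$ on the range of $q_1$. We use partial
summation in $q_1$, together with the trivial bound $|S_{q_2}(\cc)|\leq q_2$. By
Lemma \ref{l:sieve} this yields
$$
\mathcal{E}\lesssim q_2\Theta^2U^{(1-n)/2}Y^nT^{1/2-\omega}
\lesssim T^{n\delta-\omega}=T^{-\omega/2}.
$$
The proof of Proposition \ref{p:error} is now complete.

\section{The singular integral and the singular series}\label{s:local}

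It remains to prove Proposition \ref{p:local}. We start with part (i). The
function $I(\theta;\ma{0})$ is integrable by \eqref{int}, and so Fourier
inversion gives
$$
\sJ=\lim_{\ve\to0}\frac1{2\ve}\int_{|\sum\la_ix_i^2|\leq\ve}w(\x)\dd\x.
$$
Relabel the coordinates so that $\la_1\geq\tau$ and $\la_2\leq-\tau$, and put
$c=1/(2n)$. We restrict attention to the region
$$
\tfrac14c\tau^{1/2}\leq x_2\leq\tfrac12c\tau^{1/2},\qquad
|x_i|\leq c\tau/(8n)\quad(3\leq i\leq n),
$$
which has volume $\gg\tau^n$. Here $-\sum_{i\geq2}\la_ix_i^2$ lies between
$c^2\tau^2/32$ and $c^2\tau/2$. As $x_1$ runs over $[0,c]$, the function
$\la_1x_1^2$ covers $[0,c^2\tau]$ and has derivative at most $1$. Thus, for small
$\ve$, the inequality $|\sum\la_ix_i^2|\leq\ve$ holds on a set of $x_1\in[0,c]$
of measure at least $2\ve$. Since $w=1$ at all of these points, we obtain
$\sJ\gg\tau^n$.

For the other two parts we use the usual formula
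$$
\sigma_p=\lim_{k\to\infty}p^{-k(n-1)}
\#\{\x\in\La/p^k\La:~Q(\x)\equiv0\!\!\pmod{p^k}\}.
$$
The lattice $\La\otimes\Z_p$ is the orthogonal sum of its radical and of blocks
on which $b$ is $p^j$ times a unimodular form (see
\cite[Chapter 8]{cassels-rqf}). The exponents $j$, counted with multiplicity, are
the valuations of the non-zero $g_i$. The blocks with $j\leq v$ therefore have
total rank at least $5$, and so their sum contains a primitive $p$-adic zero $\x$
of $Q$. The vector $\A\x$ is not divisible by $p^{v+1}$ in $\La^*\otimes\Z_p$.
Hence the gradient $2\A\x$ has valuation at most $v+1$. Hensel's lemma now gives
$\sigma_p\geq p^{-(n-1)(2v+3)}$, which proves (ii).

Finally, suppose that $p\nmid2g_3$. Then $Q$ has rank $j\geq3$ modulo $p$. A
non-singular quadratic form in $j$ variables over $\mathbb{F}_p$ has $p^{j-1}-1$
non-trivial zeros if $j$ is odd, and at least $p^{j-1}-p^{j/2}+p^{j/2-1}-1$ if $j$
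is even. Both numbers are at least $p^{j-1}(1-1/p)$. Thus $Q$ has at least
$p^{n-1}(1-1/p)$ non-singular zeros modulo $p$, and (iii) follows on lifting them.

\end{document}
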